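\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\title[Degrees of rational maps]{Degrees of rational maps and dynamical rigidity of Fano manifolds of Picard number 1}
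\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let \(Y\) be a projective manifold whose VMRT at a general point is not a union of linear subspaces, or a Fano manifold of Picard number 1 containing a smaller projective space of positive dimension with trivial normal bundle. We show that dominant rational maps of large algebraic degree from a fixed manifold onto \(Y\) miss the B\'ezout bound by a proportion depending only on \(Y\). As applications, we extend Lazarsfeld's theorem on images of projective spaces to rational maps onto such \(Y\), and we obtain a uniform gap between the topological and algebraic degrees of rational self-maps.
\end{abstract}

\subjclass[2020]{14E05, 14J45, 14J40}
\keywords{rational map, endomorphism, B\'ezout bound, Fano manifold, VMRT}
\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over \(\mathbb{C}\), and \(n\geq 2\). Projective spaces have endomorphisms of arbitrarily large degree, and a well-known conjecture says that this distinguishes them among Fano manifolds of Picard number 1.

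\begin{conjecture}\label{conj}
If \(Y\not\cong\PP^n\) is a Fano \(n\)-fold of Picard number 1, then every surjective endomorphism of \(Y\) is an automorphism.
\end{conjecture}

The literature on Conjecture \ref{conj} covers the following situations, among others:
\begin{enumerate}
\item homogeneous and almost homogeneous manifolds (\cite{PS89}, \cite{HN11});
\item hypersurfaces (\cite{PS89}, \cite{Bea01}) and threefolds (\cite{ARV99}, \cite{HM03});
\item manifolds whose variety of minimal rational tangents (VMRT) is finite or, more generally, a union of linear subspaces (\cite{HM03}, \cite{HN11});
\item manifolds on which Bott vanishing fails (\cite{KT23}; cf.~\cite{Wan26});
\item manifolds with big tangent bundle whose VMRT is not dual defective (\cite{SZ23});
\item Galois endomorphisms (\cite{JL26}).
\end{enumerate}
A stronger conjecture of Amerik \cite{Ame97} predicts that the finite morphisms onto such a \(Y\) from a fixed manifold of Picard number 1 have bounded degree.

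Both conjectures say that a rational map of large degree onto \(Y\) must have a base point. In this paper we ask how large the base locus has to be. Let \(Y\subseteq\PP^N\) be an \(n\)-fold with hyperplane class \(H\). We say that a dominant rational map \(f\colon X\dashrightarrow Y\) of \(n\)-folds is \textit{defined by} a nef divisor \(M\) if \(f=[s_0:\cdots:s_N]\) with \(s_i\in H^0(X,\cO_X(M))\). B\'ezout's theorem gives
\[
\deg(f)\cdot H^n\leq M^n,
\]
and the difference is the contribution of the base scheme. When \(Y\) is unirational, there are such maps with \(\deg(f)\) unbounded and comparable to \(M^n\) (see Example \ref{ex-unirational}). The question is thus whether the ratio of the two sides can approach 1. Our main result shows that the base scheme always absorbs a fixed proportion of \(M^n\), up to a term of lower order.

\begin{theorem}\label{thm-main}
Let \(Y\subseteq\PP^N\) be a projective manifold of dimension \(n\) with hyperplane class \(H\). Assume one of the following.
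\begin{enumerate}
\item[(a)] For some dominating family of minimal rational curves on \(Y\), the VMRT \(\cC_y\) at a general point is not a union of linear subspaces.
\item[(b)] \(Y\) is Fano of Picard number 1 and contains a submanifold \(F\cong\PP^k\), \(0<k<n\), with trivial normal bundle.
\end{enumerate}
Then there is a number \(\varepsilon=\varepsilon(Y,H)\in(0,1)\) with the following property. For every projective \(n\)-fold \(X\) which is smooth, every very ample divisor \(A\) on \(X\), and every dominant rational map \(f\colon X\dashrightarrow Y\) defined by a nef divisor \(M\), we have
\[
\deg(f)\cdot H^n\leq(1-\varepsilon)\,M^{n-1}\cdot(M+K_X+2nA).
\]
If \textup{(a)} holds and \(Y\) has Picard number 1, one can take \(\varepsilon=1/(m+1)^2\), where \(m=(H\cdot C)\deg\cC_y\) and \(C\) is a member of the family.
\end{theorem}

No positivity is assumed for \(T_X\) or \(T_Y\), and the Picard number is arbitrary in (a). In Picard number 1, the theorem applies to every manifold covered by lines other than \(\PP^n\); see Proposition \ref{prop-examples}.

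The same method gives the following inequality, in which the source is not fixed. It says, roughly, that a correspondence between \(Y\) and \(\PP^n\) of large degree over \(Y\) cannot have both small height and small ramification over \(\PP^n\).

\begin{theorem}\label{thm-corr}
Let \((Y,H)\) satisfy \textup{(a)} or \textup{(b)}. There is a constant \(c=c(Y,H)\) such that, for every generically finite surjective morphism \(\varphi\colon Z\to Y\) from a projective manifold and every big and base-point-free divisor \(A\) on \(Z\),
\[
\deg(\varphi)\cdot H^n\leq c\,(K_Z+2nA)\cdot(\varphi^*H)^{n-1}.
\]
\end{theorem}

We add some comments on the scope of these results and on the method.

\begin{remark}\label{rmk}
\begin{enumerate}
\item If \(f\) is a morphism with \(f^*H\equiv qA\), then Theorem \ref{thm-main} gives \(\varepsilon qA^n\leq(K_X+2nA)\cdot A^{n-1}\). Thus Amerik's conjecture for these targets is the special case of an empty base scheme.
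\item The closest earlier argument known to us is Amerik's proof of boundedness for morphisms onto quadrics \cite{Ame06}, which pulls back a line together with a surface containing it. The use of trivial quotients of \(T_Y\) along minimal rational curves goes back to \cite{Laz84}, and it is central in \cite{SZ23}. We pull back the corresponding covectors, extend them over a surface with uncontrolled poles, and then show that the resulting 1-form vanishes. Allowing such poles is what makes the argument insensitive to the structure of the base scheme.
\item For some targets, such as hypersurfaces of degree at least 3, one could instead count zeros of twisted 1-forms as in \cite{ARV99} and \cite{Bea01}. That approach needs an inequality between Chern numbers of \(Y\).
\item We do not prove Theorem \ref{thm-main} for every Fano manifold \(Y\not\cong\PP^n\) of Picard number 1. The case left open is that of linear VMRTs for which the associated projective spaces are immersed but not embedded. Nor do we answer \cite[Question 1.3]{SZ23}, which also concerns morphisms of small degree.
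\end{enumerate}
\end{remark}

We turn to the applications. Lazarsfeld \cite[Theorem 4.1]{Laz84} proved that the only smooth \(n\)-dimensional image of \(\PP^n\) under a morphism is \(\PP^n\). For \(X=\PP^n\) the error term in Theorem \ref{thm-main} can be removed, which gives a constraint on all unirational parametrizations.

\begin{theorem}\label{thm-pn}
Let \(Y\) and \(\varepsilon\) be as in Theorem \ref{thm-main}. Every dominant rational map \(f\colon\PP^n\dashrightarrow Y\) given by forms of degree \(q\) satisfies
\[
\deg(f)\cdot\deg(Y)\leq(1-\varepsilon)\,q^n.
\]
In particular, \(\deg(f)\leq\frac49q^n\) if \(Y\) is a smooth quadric of dimension \(n\geq3\).
\end{theorem}

Next, let \(f\) be a dominant rational self-map of a Fano manifold \(Y\) of Picard number 1. Its \textit{algebraic degree} is the positive integer \(q(f)\) with \(f^*H\sim q(f)H\). Conjecture \ref{conj} amounts to the strict inequality \(\deg(f)<q(f)^n\) for all \(f\notin\mathrm{Aut}(Y)\). We obtain a uniform gap.

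\begin{theorem}\label{thm-self}
Let \(Y\) be a Fano \(n\)-fold of Picard number 1 satisfying \textup{(a)} or \textup{(b)}. There is \(\varepsilon'>0\) such that every dominant rational self-map \(f\) of \(Y\) which is not an automorphism satisfies
\[
\deg(f)\leq(1-\varepsilon')\,q(f)^n.
\]
If moreover \(q(f^j)=q(f)^j\) for all \(j\geq 1\), then the first and last dynamical degrees satisfy \(\lambda_n(f)\leq(1-\varepsilon')\lambda_1(f)^n\).
\end{theorem}

Condition (a) is complementary to item (3) of the list above. Hence Theorem \ref{thm-self} and \cite{HN11} together also yield Conjecture \ref{conj}.

Finally, we record some classes to which all of these theorems apply.

\begin{proposition}\label{prop-examples}
A Fano \(n\)-fold \(Y\not\cong\PP^n\) of Picard number 1 satisfies \textup{(a)} or \textup{(b)} in each of the following cases:
\begin{enumerate}
\item \(Y\) is covered by lines in some projective embedding, e.g.\ \(Y\) is rational homogeneous;
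\item the VMRT at a general point has positive dimension and is not dual defective;
\item \(Y\) is a complete intersection in a projective space, or \(n=3\).
\end{enumerate}
\end{proposition}

\section{Proofs of Theorems \ref{thm-main} and \ref{thm-corr}}

We begin with the facts on rational curves and the vanishing theorems that we use.

A \textit{dominating family of minimal rational curves} on a projective manifold \(Y\) is an irreducible component \(\cK\) of the normalized space of rational curves such that, for general \(y\in Y\), the members through \(y\) form a non-empty proper family. Fix a general point \(y\) and let \(\cK_y\) be the normalization of this family. By \cite[Theorems 3.3 and 3.4]{Keb02}, the universal \(\PP^1\)-bundle over \(\cK_y\) has a section which is contracted to \(y\) and along which all members are immersed. The tangent directions along this section define a finite morphism \(\tau_y\colon\cK_y\to\PP(\Omega_{Y,y})\), whose image is the VMRT \(\cC_y\). By \cite[Theorem 1]{HM04}, \(\tau_y\) is birational onto \(\cC_y\).

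On the normalization \(C\cong\PP^1\) of a general member of \(\cK_y\), we have
\[
T_Y|_C\cong\cO(2)\oplus\cO(1)^{\oplus p}\oplus\cO^{\oplus(n-p-1)},\qquad p=\dim\cC_y.
\]
The fibre of the positive part at \(y\) is the affine tangent space of \(\cC_y\) at \(\tau_y([C])\); see \cite[Proposition 1.4]{Hwa01}. Hence every covector at \(y\) annihilating this space extends to a section of \(\Omega_Y|_C\).

\begin{lemma}\label{lem-van}
Let \(S\) be a smooth projective surface and \(P\) an ample \(\QQ\)-divisor on \(S\). Then
\begin{enumerate}
\item \(H^1(S,\cO_S(-\lceil P\rceil))=0\);
\item \(H^0(S,\Omega_S(\log\Delta)(-\lceil P\rceil))=0\) for every simple normal crossing divisor \(\Delta\).
\end{enumerate}
\end{lemma}

\begin{proof}
Both statements are well known. The multiplier ideal \(\mathcal{J}\) of \(\lceil P\rceil-P\) has finite colength, since the coefficients of this divisor are less than 1. Nadel vanishing \cite[Theorem 9.4.8]{Laz04} gives \(H^1(S,\cO_S(K_S+\lceil P\rceil)\otimes\mathcal{J})=0\). Therefore \(H^1(S,\cO_S(K_S+\lceil P\rceil))=0\), and (1) follows by Serre duality. As \(\lceil P\rceil\) is big, (2) is the Bogomolov--Sommese vanishing theorem \cite[Corollary 6.9]{EV92}.
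\end{proof}

Conditions (a) and (b) enter only through the following notion.

\begin{definition}\label{def-test}
A \textit{test surface} on \(Y\) consists of a smooth projective surface \(S\), a morphism \(\mu\colon S\to Y\), a fibration \(S\to T\) over a smooth curve with a section \(\sigma\) and a smooth fibre \(C\), and an element
\[
\alpha\in H^0(B,\mu^*\Omega_Y|_B),\qquad B=\sigma+C,
\]
whose image \(\bar\alpha\in H^0(B,\Omega_S|_B)\) has two properties:
\begin{enumerate}
\item the images of \(\bar\alpha\) in \(\Omega_\sigma\) and in \(\Omega_C\) are zero;
\item \(\bar\alpha|_\sigma\in H^0(\sigma,\Omega_S|_\sigma)\) is not zero.
\end{enumerate}
We call \(\mu(\sigma)\), which is a point or a curve, the \textit{core} of the test surface. We equip \(S\) with the \(\QQ\)-divisor
\[
L=C+a\sigma,\qquad a=1/\max\{1,-\sigma^2\}.
\]
It is nef and big, and \(0\leq L\leq B\). We say that \(Y\) \textit{has enough test surfaces} if no countable union of proper closed subsets of \(Y\) contains all the cores.
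\end{definition}

\begin{notation}\label{not}
Let \(\varphi\colon Z\to Y\) be a generically finite surjective morphism of degree \(d\) between projective manifolds of dimension \(n\). Suppose that we are given the following data.
\begin{enumerate}
\item A nef divisor \(A\) on \(Z\) and an injection \(\theta\colon\cG=\cO_Z(-2A)^{\oplus n}\to\Omega_Z\). We use \(\theta\) to regard \(\cG\) as a sheaf of rational 1-forms.
\item An effective divisor \(W\) with \(\varphi^*\Omega_Y\subseteq\cG(W)\). In other words, there is a homomorphism \(j\colon\varphi^*\Omega_Y\to\cG(W)\) such that \(\theta\circ j\) is the pull-back of forms multiplied by the canonical section \(w\) of \(\cO_Z(W)\).
\item A number \(\kappa\in\{1,2\}\) such that \(W+\kappa\varphi^*H\) is nef.
\end{enumerate}
Let \(Y^\circ\subseteq Y\setminus\varphi(W)\) be a dense open subset over which \(\varphi\) is finite \'etale. Given a test surface whose core meets \(Y^\circ\), we resolve each irreducible component of \(S\times_YZ\) that dominates \(S\). This gives finitely many smooth projective surfaces \(S'\), with projections \(h\colon S'\to S\) and \(\nu\colon S'\to Z\). We choose them so that \(\Delta=(h^*B)_{\mathrm{red}}\) has simple normal crossings. The degrees of the maps \(h\) add up to \(d\), and \(W'=\nu^*W\) is a well-defined effective divisor on \(S'\).
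\end{notation}

The next proposition is the main step of the paper.

\begin{proposition}\label{prop-key}
In Notation \ref{not}, the divisor \(h^*L-W'\) is not big on any of the surfaces \(S'\).
\end{proposition}

\begin{proof}
Suppose that it is big. By Kodaira's lemma, there is an effective \(\QQ\)-divisor \(G\) such that \(P=h^*L-W'-G\) is ample. Write \(\lceil h^*L-G\rceil=B_1-G_1\), where \(B_1\) and \(G_1\) are effective without common components. Then
\begin{equation}\label{eq-round}
B_1\leq h^*B\qquad\text{and}\qquad-\lceil P\rceil=W'+G_1-B_1.
\end{equation}
Since \(P\leq B_1\) and \(h^*C\) is nef and non-zero, we have \(B_1\cdot h^*C\geq P\cdot h^*C>0\). A component of \(h^*B\) which does not dominate \(\sigma\) lies in a fibre of \(S'\to T\), so it has degree zero against \(h^*C\). Hence \(B_1\) has a component \(\sigma_1\) dominating \(\sigma\). This curve is not contained in \(G_1\). Because the core meets \(Y^\circ\), it is not contained in \(W'\) either, and \(h\) is \'etale at its generic point.

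The section \(\alpha\) pulls back to a section of \(h^*\mu^*\Omega_Y=\nu^*\varphi^*\Omega_Y\) on the scheme \(h^*B\), and hence on the subscheme \(B_1\). Apply \(j\) and multiply by the canonical section \(g\) of \(\cO_{S'}(G_1)\). We obtain
\[
g\cdot j(h^*\alpha)\in H^0\bigl(B_1,(\nu^*\cG)(W'+G_1)|_{B_1}\bigr).
\]
By \eqref{eq-round}, the sheaf \((\nu^*\cG)(W'+G_1-B_1)\) is a direct sum of copies of \(\cO_{S'}(-\lceil P+2\nu^*A\rceil)\). Its first cohomology vanishes by Lemma \ref{lem-van}(1). Hence \(g\cdot j(h^*\alpha)\) extends to a section of \((\nu^*\cG)(W'+G_1)\) on \(S'\). Let
\[
\beta\in H^0(S',\Omega_{S'}(W'+G_1))
\]
be the image of this extension under \(\nu^*\cG\to\nu^*\Omega_Z\to\Omega_{S'}\).

Let \(\eta\) be a 1-form lifting \(\bar\alpha\) on a neighbourhood in \(S\) of a point of \(B\). Over this neighbourhood, the construction gives
\begin{equation}\label{eq-beta}
\beta-gw\cdot h^*\eta\in\Omega_{S'}(W'+G_1-B_1).
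\end{equation}
By Definition \ref{def-test}(1), \(\eta\) restricts to zero on each component of \(B\). This means that \(\eta\) is a section of \(\Omega_S(\log B)(-B)\). For instance, if \(B=\{uv=0\}\) locally, then \(\eta\) is a combination of \(v\,du\) and \(u\,dv\). Logarithmic forms pull back to logarithmic forms, so \(h^*\eta\) is a section of \(\Omega_{S'}(\log\Delta)(-h^*B)\). Now \eqref{eq-round} and \eqref{eq-beta} show that
\[
\beta\in H^0\bigl(S',\Omega_{S'}(\log\Delta)(-\lceil P\rceil)\bigr).
\]
By Lemma \ref{lem-van}(2), \(\beta=0\). Restricting \eqref{eq-beta} to the generic point of \(\sigma_1\), we get \(\bar\alpha|_\sigma=0\). This contradicts Definition \ref{def-test}(2).
\end{proof}

We now convert this into a numerical statement.

\begin{proposition}\label{prop-num}
Assume that \(Y\) has enough test surfaces. Then there is \(c=c(Y,H)>0\) such that, for all data as in Notation \ref{not},
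\begin{equation}\label{eq-main}
d\cdot H^n\leq c\,W\cdot(\varphi^*H)^{n-1}.
\end{equation}
Suppose moreover that \(Y\) has Picard number 1 and that, for a fixed number \(m\), a general point of \(Y\) lies on the core of a test surface with \(\mu^*H\equiv m'L\) for some \(0<m'\leq m\). Then \eqref{eq-main} holds with \(c=m(\kappa m+2)\).
\end{proposition}

\begin{proof}
Take a test surface whose core meets \(Y^\circ\), and put \(D=h^*L-W'\) on one of the surfaces \(S'\). As \(D\) is not big and \(h^*L\) is nef, Riemann--Roch gives \(D^2\leq0\) or \(D\cdot h^*L\leq0\). Since \(W'\) is effective and \(W'+\kappa h^*\mu^*H\) is nef, we have \(W'^2\geq-\kappa\,W'\cdot h^*\mu^*H\). In both cases it follows that
\[
(h^*L)^2\leq W'\cdot h^*\Lambda,\qquad\text{where }\Lambda=2L+\kappa\mu^*H.
\]
Summing over the surfaces \(S'\), we obtain
\begin{equation}\label{eq-sum}
d\cdot L^2\leq\sum_{S'}\nu^*W\cdot h^*\Lambda.
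\end{equation}

We claim that every nef divisor \(\Gamma\) on \(Z\) satisfies
\begin{equation}\label{eq-push}
\sum_{S'}\nu^*\Gamma\cdot h^*\Lambda\leq\varphi_*\Gamma\cdot\mu_*\Lambda.
\end{equation}
By continuity and homogeneity, we may assume that \(\Gamma\) is a general very ample divisor. Then \(\sum h_*\nu^*\Gamma\) and \(\mu^*\varphi_*\Gamma\) are effective divisors on \(S\). They agree on \(\mu^{-1}(Y^\circ)\), since \(\varphi\) is finite \'etale over \(Y^\circ\). By the generality of \(\Gamma\), the first of them has no component outside this open set. Hence it is at most the second, and \eqref{eq-push} follows because \(\Lambda\) is nef.

For \(\Gamma=\varphi^*H\), equality holds in \eqref{eq-push}. Since \(W+\kappa\varphi^*H\) is nef, \eqref{eq-push} therefore holds for \(\Gamma=W\) as well. Together with \eqref{eq-sum}, this gives
\begin{equation}\label{eq-Y}
d\cdot L^2\leq\varphi_*W\cdot\mu_*(2L+\kappa\mu^*H).
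\end{equation}

The numerical data \((L^2,\mu_*L,\mu_*\mu^*H)\) of test surfaces take countably many values. By assumption, for one of these values the union of the corresponding cores is Zariski dense. Fix such a value; it is independent of \(\varphi\). Whatever \(Y^\circ\) is, it meets one of these cores, so \eqref{eq-Y} holds with these fixed data. The class \(H^{n-1}\) is positive on every non-zero pseudo-effective divisor class. By compactness, any fixed curve class is bounded above on the pseudo-effective cone by a multiple of \(H^{n-1}\). Thus \eqref{eq-Y} implies \eqref{eq-main}.

For the last assertion, note that \(H\cdot\mu_*L=m'L^2\). In Picard number 1 this gives \(\mu_*L\equiv(m'L^2/H^n)H^{n-1}\). So \eqref{eq-Y} reads \(d\cdot H^n\leq m'(\kappa m'+2)\,\varphi_*W\cdot H^{n-1}\).
\end{proof}

It remains to construct test surfaces.

\begin{proposition}\label{prop-a}
Assume \textup{(a)}. Then a general point \(y\in Y\) is the core of a test surface with \(\mu^*H\equiv m'L\), where \(0<m'\leq(H\cdot C)\deg\cC_y\).
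\end{proposition}

\begin{proof}
Let \(\cC\) be a non-linear irreducible component of \(\cC_y\). It has positive dimension and degree \(\delta\geq2\). Let \(T_0\) be a general curve section of \(\cC\) by a linear subspace, with normalization \(T\). Since \(\tau_y\) is birational, \(T\to T_0\) lifts to \(\cK_y\). Pulling back the universal family, we get a \(\PP^1\)-bundle \(S\to T\), a morphism \(\mu\colon S\to Y\), and a section \(\sigma\) with \(\mu(\sigma)=\{y\}\).

The normal bundle of \(\sigma\) is the pull-back of \(\cO(-1)\) by \(\tau_y\), so \(\sigma^2=-\delta\). Let \(C\) be a general fibre. Then \(L=C+\sigma/\delta\), and \(\mu^*H\cdot\sigma=0\) gives \(\mu^*H\equiv(H\cdot C)\delta L\).

Let \(\mathbb{T}\) be the embedded tangent space of \(\cC\) at \(\tau_y([C])\). By transversality, it meets the linear subspace defining \(T_0\) in a line. Since \(T_0\) is not a line, there is a covector \(\alpha_y\in\Omega_{Y,y}\) which vanishes on \(\mathbb{T}\) but not on \(T_0\). As recalled above, \(\alpha_y\) extends to a section of \(\mu^*\Omega_Y|_C\). It also extends as a constant section of the trivial bundle \(\mu^*\Omega_Y|_\sigma\). The two sections glue to a section \(\alpha\) on \(\sigma+C\).

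The image of \(\alpha\) in \(\Omega_\sigma\) is zero because \(\sigma\) is contracted, and its image in \(\Omega_C\) is zero because \(C\cong\PP^1\). At the point of \(\sigma\) over a general \(t\in T\), the form \(\bar\alpha\) is non-zero on the tangent line of the fibre, since \(\alpha_y\) does not vanish on \(T_0\).
\end{proof}

In case (b), we show that a lack of test surfaces makes the web of deformations of \(F\) pairwise integrable. The branch divisor of the universal family then gives a contradiction. This use of the branch divisor comes from \cite{HM03}, and for \(k=1\) the failure of pairwise integrability is due to Hwang \cite{Hwa17}.

\begin{proposition}\label{prop-b}
If \textup{(b)} holds, then \(Y\) has enough test surfaces.
\end{proposition}

\begin{proof}
Suppose that all cores lie in a countable union \(\Sigma\) of proper closed subsets of \(Y\).

The submanifolds isomorphic to \(\PP^k\) with trivial normal bundle form a smooth open subset of the Hilbert scheme of \(Y\), of dimension \(n-k\). Let \(\cH\) be the connected component containing \([F]\), and \(\pi\colon U\to\cH\) the universal family. For every member \(F\) we have \(N_{F/Y}=T_{[F]}\cH\otimes\cO_F\), so the evaluation map \(U\to Y\) is \'etale. By Zariski's main theorem, \(U\) is open in a normal variety \(\bar U\) on which the evaluation extends to a finite morphism \(e\colon\bar U\to Y\).

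We have \(\deg e\geq2\). Otherwise \(U\) would be open in \(Y\), and the members parametrized by a hypersurface of \(\cH\) would sweep out a divisor disjoint from a general member. This is impossible in Picard number 1.

Choose a dense Zariski open subset \(Y_1\subseteq Y\) with \(e^{-1}(Y_1)\subseteq U\). On a small ball in \(Y_1\), the sheets of \(e\) define submersions \(\pi_i\) to \(\cH\), and thus foliations \(\cF_i=\ker d\pi_i\). Their leaves through a point are germs of distinct members. After shrinking \(Y_1\), we may assume that all sums of the \(\cF_i\) have constant rank on every such ball.

\par\vskip 0.5pc\noindent
\textbf{Step 1.} \textit{We have \(\cF_i\cap\cF_j=0\) for \(i\neq j\).}

Otherwise the intersection is a foliation of positive rank. Then the corresponding members \(F_i,F_j\) through any point \(y\) of the ball share a complete irreducible curve through \(y\). On this curve \(T_{F_j}\) is ample and \(N_{F_i/Y}\) is trivial, so the natural map between them is zero. Thus \(\cF_i=\cF_j\) on the ball, and \(F_i=F_j\), which is absurd.

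\par\vskip 0.5pc\noindent
\textbf{Step 2.} Let \(\ell\) be a line in a member \(F_1\cong\PP^k\) such that \(\ell\) meets \(Y_1\setminus\Sigma\). Let \(T\) be the normalization of a component of \(e^{-1}(\ell)\) dominating \(\ell\), and let \(T^\circ\) be the part over \(Y_1\). A point \(t\in T^\circ\) determines a point \(y_t\in\ell\) and a member \(F_t\ni y_t\). Let \(V_t\) be the image of \(T_{y_t}F_t\) in \(N_{F_1/Y,y_t}=T_{[F_1]}\cH\). We claim that \textit{\(V_t\) is independent of \(t\).}

Suppose that \(V_{t_1}\not\subseteq V_{t_0}\). Pick a linear form \(\lambda\) on \(T_{[F_1]}\cH\) vanishing on \(V_{t_0}\) but not on \(V_{t_1}\), and view it as a section of \(N^*_{F_1/Y}\subseteq\Omega_Y|_{F_1}\). Over an open subset of \(T^\circ\) containing \(t_0\) and \(t_1\), choose an algebraic family of lines \(C_t\subseteq F_t\) through \(y_t\) such that \(\lambda\) is non-zero on \(T_{y_{t_1}}C_{t_1}\). Complete this \(\PP^1\)-bundle to a smooth projective surface \(S\to T\) on which the evaluation \(\mu\colon S\to Y\) is a morphism. The points \(y_t\) define a section \(\sigma\) with \(\mu(\sigma)=\ell\). Put \(C=C_{t_0}\).

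The covector \(\lambda(y_{t_0})\) is conormal to \(F_{t_0}\), so it extends to a section of the trivial bundle \(N^*_{F_{t_0}/Y}\). Take this section on \(C\), and the pull-back of \(\lambda\) on \(\sigma\). They glue to a section \(\alpha\). Condition (1) of Definition \ref{def-test} holds because \(\ell\subseteq F_1\) and \(C\subseteq F_{t_0}\), and condition (2) holds at the point over \(t_1\). We have found a test surface with core \(\ell\not\subseteq\Sigma\), a contradiction.

\par\vskip 0.5pc\noindent
\textbf{Step 3.} \textit{Each distribution \(\cF_i+\cF_j\) is integrable.}

Every tangent direction of \(\PP^k\) is tangent to a line. By Step 2, the map \(y\mapsto d\pi_i(\cF_{j,y})\) to the Grassmann bundle of \(T_{\cH}\) has zero derivative along \(\cF_i\) at all points outside \(\Sigma\). By continuity this holds everywhere on the ball. Hence \(\cF_i+\cF_j\) is locally the inverse image under \(\pi_i\) of a distribution on \(\cH\), so \([\cF_i,\cF_j]\subseteq\cF_i+\cF_j\). As \(\cF_i\) and \(\cF_j\) are integrable, so is their sum.

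\par\vskip 0.5pc\noindent
\textbf{Step 4.} \textit{Monodromy along a line.}

The Fano manifold \(Y\) is simply connected. By purity, \(e\) is branched along a non-zero divisor, which is ample. The family of all lines in all members has a smooth evaluation map to \(Y\). So a very general such line \(\ell\subseteq F_1\) meets the branch divisor transversally at smooth points, and it contains a point \(y\in Y_1\setminus\Sigma\).

The monodromy of \(e\) around any of these intersection points is non-trivial. Hence \(e^{-1}(\ell)\) has a component of degree at least 2 over \(\ell\); let \(T\) be its normalization. It differs from the lift of \(\ell\) to \(\pi^{-1}([F_1])\), which has degree 1. Two points of \(T\) over \(y\) thus give members \(F_2,F_3\ni y\) such that \(F_1,F_2,F_3\) are distinct. Number the foliations near \(y\) accordingly. Step 2 gives \(\cF_3\subseteq\cF_1\oplus\cF_2\) at \(y\). By constancy of ranks, the inclusion holds near \(y\).

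\par\vskip 0.5pc\noindent
\textbf{Step 5.} \textit{The contradiction.}

Consider the connected component of the \'etale cover \(e^{-1}(F_1\cap Y_1)\) of \(F_1\cap Y_1\) which contains \(T^\circ\). By Step 1, \(\pi\) is an immersion on it. Hence the closure \(\cT\subseteq\cH\) of its image is irreducible of dimension \(k\). It contains \([F_2]\) and \([F_3]\).

Let \(V\) be the germ at \(y\) of the leaf of \(\cF_1\oplus\cF_2\). It has dimension \(2k\) and is foliated by \(\cF_3\), so \(\pi_3(V)\) is a germ of dimension \(k\). By Step 1, \(\pi_3\) maps each of the germs \((F_1,y)\) and \((F_2,y)\) isomorphically onto \(\pi_3(V)\). The first fact shows that \(\pi_3(V)\) lies in \(\cT\) and is Zariski dense there. The second shows that all members parametrized by \(\pi_3(V)\) meet \(F_2\). Since meeting \(F_2\) is a closed condition, every member of \(\cT\) meets \(F_2\).

On the other hand, \(e\) is \'etale along the compact fibre \(\pi^{-1}([F_2])\) and injective on it. It is therefore injective on a neighbourhood of this fibre. So the members close to \(F_2\), other than \(F_2\) itself, are disjoint from \(F_2\). This is a contradiction, because \([F_2]\) is not an isolated point of \(\cT\).
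\end{proof}

By Propositions \ref{prop-a} and \ref{prop-b}, inequality \eqref{eq-main} is available under either (a) or (b). The two theorems follow from two different choices of \(W\).

\begin{proof}[Proof of Theorem \ref{thm-main}]
Write \(f=[s_0:\cdots:s_N]\). Let \(p\colon Z\to X\) be a resolution on which the ideal generated by the \(s_i\) becomes \(\cO_Z(-E)\). Then \(\varphi=f\circ p\) is a morphism and \(\varphi^*H\sim p^*M-E\).

We first check that \(\varphi^*\Omega_Y\subseteq(p^*\Omega_X)(E)\). Trivialize \(\cO_X(M)\) locally, and work on an open subset of \(Z\) where, say, \(p^*s_0\) generates \(\cO_Z(-E)\). There the functions \(s_i/s_0\) are regular, and \(\varphi^*\Omega_Y\) is generated by the forms
\[
d\Bigl(\frac{s_i}{s_0}\Bigr)=\frac1{s_0}\Bigl(ds_i-\frac{s_i}{s_0}\,ds_0\Bigr).
\]
These are sections of \((p^*\Omega_X)(E)\), as required.

Since \(A\) is very ample, \(\Omega_X(2A)\) is globally generated. Choosing \(n\) general sections gives an injection \(\cG_X=\cO_X(-2A)^{\oplus n}\to\Omega_X\). Its determinant vanishes on a divisor \(\Theta\in|K_X+2nA|\), which is nef. By Cramer's rule, \(\Omega_X\subseteq\cG_X(\Theta)\). Hence Notation \ref{not} applies with
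\[
\cG=p^*\cG_X,\qquad W=E+p^*\Theta,\qquad\kappa=1;
\]
indeed \(W+\varphi^*H\sim p^*(M+\Theta)\) is nef. As \((\varphi^*H)^n=d\cdot H^n\), inequality \eqref{eq-main} becomes
\[
(1+c)\,d\cdot H^n\leq c\,p^*(M+\Theta)\cdot(\varphi^*H)^{n-1}.
\]
The divisors \(M\), \(\Theta\) and \(\varphi^*H\) are nef, and \(p^*M-\varphi^*H\sim E\) is effective. So the right-hand side is at most \(c\,(M+\Theta)\cdot M^{n-1}\). This proves the theorem with \(\varepsilon=1/(1+c)\).

If (a) holds and the Picard number is 1, then Propositions \ref{prop-num} and \ref{prop-a} allow \(c=m(m+2)\), which gives \(\varepsilon=1/(m+1)^2\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-corr}]
Choose sections \(t_0,\dots,t_n\) of \(\cO_Z(A)\) such that \(t_1/t_0,\dots,t_n/t_0\) are algebraically independent. The forms \(t_0dt_i-t_idt_0\) define an injection \(\cG=\cO_Z(-2A)^{\oplus n}\to\Omega_Z\), whose determinant vanishes on some \(\Theta\in|K_Z+2nA|\). Cramer's rule gives an inclusion \(\varphi^*\Omega_Y\to\cG(\Theta)\).

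Let \(\mathcal{I}\) be the sum of \(\cO_Z(-\Theta)\) and the ideal generated by the matrix entries of this inclusion. Then \(\mathcal{I}\otimes\cO_Z(\Theta+2\varphi^*H)\) is a quotient of
\[
\cO_Z(2\varphi^*H)\oplus\bigl(\varphi^*(\Omega_Y(2H))\otimes\cO_Z(2A)\bigr)^{\oplus n},
\]
so it is globally generated. Let \(p\colon Z'\to Z\) be a resolution with \(\mathcal{I}\cdot\cO_{Z'}=\cO_{Z'}(-\Gamma)\), and set \(W=p^*\Theta-\Gamma\). Then \(0\leq W\leq p^*\Theta\), the divisor \(W+2p^*\varphi^*H\) is nef, and \(p^*\varphi^*\Omega_Y\subseteq(p^*\cG)(W)\). Thus Notation \ref{not} applies to \(\varphi\circ p\) with \(\kappa=2\). By \eqref{eq-main},
\[
d\cdot H^n\leq c\,W\cdot(p^*\varphi^*H)^{n-1}\leq c\,\Theta\cdot(\varphi^*H)^{n-1}.\qedhere
\]
\end{proof}

\section{Examples and Proof of Proposition \ref{prop-examples}}

Two examples show the limits of Theorem \ref{thm-main}.

\begin{example}[Unirational targets]\label{ex-unirational}
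Let \(u\colon\PP^n\dashrightarrow Y\) be dominant and given by forms of degree \(b\). For any \((X,A)\) and \(r\geq1\), general sections of \(\cO_X(rA)\) define a finite morphism \(g_r\colon X\to\PP^n\). The map \(u\circ g_r\) is defined by \(M=brA\), and its degree is \(\deg(u)\,b^{-n}M^n\). So the order of growth in Theorem \ref{thm-main} is optimal for unirational \(Y\). For a quadric, the inverse of the projection from a point gives maps from \(\PP^n\) with \(q=2r\) and degree \((q/2)^n\). We make no claim that the constant \(4/9\) in Theorem \ref{thm-pn} is optimal.
\end{example}

\begin{example}[Higher Picard number]
The surface \(Y=\PP^1\times\PP^1\) contains rational curves with trivial normal bundle. For every \(q\) it has an endomorphism with \(f^*H\sim qH\), and this attains the B\'ezout bound. Hence the condition on the Picard number in (b) cannot be dropped.
\end{example}

\begin{proof}[Proof of Proposition \ref{prop-examples}]
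(1) Take a dominating family of lines, and let \(y\) be a general point. If (a) fails for this family, then a component of \(\cC_y\) is a linear space, say of dimension \(k-1\). The corresponding lines \(\ell\) fill a linear subspace \(F\cong\PP^k\) of \(Y\) and satisfy \(-K_Y\cdot\ell=k+1\). We have \(k<n\) because \(Y\not\cong\PP^n\).

Every line through \(y\) is free. So for every line \(\ell\subseteq F\) through \(y\), the bundle \(N_{F/Y}|_\ell\) is nef of degree zero, and hence trivial. A vector bundle on \(\PP^k\) which is trivial on all lines through one point is trivial \cite[Chapter I, Theorem 3.2.1]{OSS80}. Thus (b) holds. A rational homogeneous space of Picard number 1 is covered by lines in its minimal embedding.

(2) A union of positive-dimensional linear subspaces is dual defective. So (a) holds.

(3) A Fano complete intersection of index at least 2 is covered by lines, and one of index 1 is covered by conics; see \cite[Proof of Lemma 4.2]{SZ23}. In the second case, a conic through a general point is smooth and free, and its normal bundle has degree zero. The normal bundle is therefore trivial, and (b) holds. Every Fano threefold of Picard number 1 other than \(\PP^3\) and the quadric contains a smooth rational curve with trivial normal bundle; see \cite[Introduction]{Hwa17}. The quadric is covered by (1).
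\end{proof}

\section{Rational maps from certain projective manifolds}

\subsection{Projective spaces, Proof of Theorem \ref{thm-pn}}

\begin{proof}[Proof of Theorem \ref{thm-pn}]
Let \(g_r\) be the endomorphism of \(\PP^n\) raising the coordinates to the \(r\)-th power. The map \(f\circ g_r\) has degree \(r^n\deg(f)\) and is given by forms of degree \(qr\). Theorem \ref{thm-main}, with \(A\) a hyperplane, gives
\[
r^n\deg(f)\cdot\deg(Y)\leq(1-\varepsilon)(qr)^{n-1}(qr+n-1).
\]
Divide by \(r^n\) and let \(r\to\infty\) to get the first assertion. For a smooth quadric of dimension \(n\geq3\), the VMRT of lines is a smooth quadric of dimension \(n-2\). Hence \(m=2\) and we may take \(\varepsilon=1/9\). Since \(\deg(Y)=2\), we obtain \(\deg(f)\leq\frac49q^n\).
\end{proof}

\subsection{Self-maps, Proof of Theorem \ref{thm-self}}

\begin{proof}[Proof of Theorem \ref{thm-self}]
Embed \(Y\) by a complete very ample linear system \(|H|\), and write \(q=q(f)\). Then \(f\) is defined by \(qH\). If \(q=1\), the pull-back \(f^*\) is an injective, hence bijective, endomorphism of \(H^0(Y,\cO_Y(H))\), and \(f\) is an automorphism. So \(q\geq2\).

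Apply Theorem \ref{thm-main} with \(X=Y\) and \(A=H\). As \(-K_Y\) is ample, we get \(\deg(f)\leq(1-\varepsilon)q^{n-1}(q+2n)\). Hence there is an integer \(q_0\), depending only on \((Y,H)\), such that
\begin{equation}\label{eq-large}
\deg(f)\leq(1-\varepsilon/2)\,q^n\qquad\text{whenever }q\geq q_0.
\end{equation}

Now let \(2\leq q<q_0\). The map \(f\) is not a morphism, since otherwise a high iterate would violate \eqref{eq-large}. Let \(b\colon\widetilde Y\to Y\) be the blow-up of a point of the base scheme, with exceptional divisor \(E_0\). Choose a resolution \(\varphi\colon Z\to Y\) of \(f\) as in the proof of Theorem \ref{thm-main}, with \(Z\) dominating \(\widetilde Y\). Then \(E\) is at least the pull-back of \(E_0\). For small \(t>0\) the divisor \(qb^*H-tE_0\) is ample, so
\[
\deg(f)\cdot H^n=\mathrm{vol}(\varphi^*H)\leq\mathrm{vol}(qb^*H-tE_0)=q^nH^n-t^n.
\]
Since \(\deg(f)\) is an integer, \(\deg(f)\leq q^n-1\leq(1-q_0^{-n})q^n\). We may therefore take \(\varepsilon'=\min\{\varepsilon/2,q_0^{-n}\}\).

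The last assertion follows from \(\lambda_n(f)=\deg(f)\) and \(\lambda_1(f)=\lim_j q(f^j)^{1/j}\).
\end{proof}

\end{document}
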